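# Almost reducibility of circle diffeomorphisms: the exact range of regularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** A circle diffeomorphism is $C^r$-almost reducible if its conjugates accumulate on a rotation in the $C^r$ topology. Let $2\le r\le s\le\infty$. We prove that every $C^s$ circle diffeomorphism with irrational rotation number is $C^r$-almost reducible if and only if $r<s$, or $r=s=2$, or $r=s=\infty$. The case $r=s=2$ answers a question from Navas's ICM 2018 problem list. The failure for $2<r=s<\infty$ answers negatively a question of Eynard-Bontemps and Militon.

## 1. Introduction

Write $R_\alpha(x)=x+\alpha$ and $T=R_1$. Let $\mathcal D^s$ be the group of increasing $C^s$ diffeomorphisms of $\mathbb R$ commuting with $T$, that is, of lifts of circle diffeomorphisms. Non-integer exponents denote Hölder classes. A map $f\in\mathcal D^r$ with rotation number $\alpha$ is **$C^r$-almost reducible** if $h_nfh_n^{-1}\to R_\alpha$ in $C^r$ for some $h_n\in\mathcal D^r$.

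The question whether this always holds for irrational $\alpha$ goes back to Herman [H, Ch. VII]. The best previous results I know of are these.

* It holds in class $C^1$ (Navas [N1]).
* Convergence in the $C^{1+\mathrm{bv}}$ sense holds if $f$ is $C^2$ (Herman [H]), and even if $Df$ is only absolutely continuous (Navas [N3]).
* In class $C^2$ it holds if $f$ is assumed to be $C^1$-conjugate to the rotation ([H], [N3, Theorem 4]). The general $C^2$ case is Question 25 of [N2].
* In class $C^\infty$ it holds for Diophantine $\alpha$, by linearization [H, Y], and for a Baire-generic set of $\alpha$ (Benhenda [B]). Avila and Krikorian have announced it for all irrational $\alpha$. Their proof was still unpublished in July 2026 [EN], and I have not seen it.

Eynard-Bontemps and Militon [EM, Introduction, question 3] ask whether, for $2\le r<\infty$, every $C^r$ diffeomorphism with $V_\infty(f):=\lim \frac1n\operatorname{var}(\log Df^n)=0$ is $C^r$-almost reducible. The condition $V_\infty(f)=0$ is automatic for irrational rotation number [N3]. For $C^s$ interval diffeomorphisms with $V_\infty=0$, Eynard-Bontemps and Navas [EN] prove $C^r$-almost reducibility when $r<s/2$. They suggest that renormalization should give a similar statement for irrational rotation numbers.

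We settle the irrational case for all $2\le r\le s\le\infty$.

**Theorem A.** *Every $f\in\mathcal D^2$ with irrational rotation number is $C^2$-almost reducible.*

**Theorem B.** *Let $2\le r<s\le\infty$. Every $f\in\mathcal D^s$ with irrational rotation number is $C^r$-almost reducible, by $C^\infty$ conjugacies. Consequently every $f\in\mathcal D^\infty$ with irrational rotation number is $C^\infty$-almost reducible.*

**Theorem C.** *For every real $r>2$ there are $f\in\mathcal D^r$, with irrational rotation number $\alpha$, and $\varepsilon_0>0$ such that $\|g-R_\alpha\|_{C^r}\ge\varepsilon_0$ for every $g\in\mathcal D^r$ that is bi-Lipschitz conjugate to $f$ on the circle. The map $f$ is a $C^r$ limit of $C^\infty$ diffeomorphisms.*

The last sentence of Theorem B is the statement announced by Avila and Krikorian. The other assertions are new to my knowledge.

The Main Theorem of [EM] says that, for elements of $\mathrm{Diff}^\infty_+(S^1)$ with a periodic orbit, being a distortion element, being almost reducible, and having $V_\infty=0$ are equivalent. It also says that almost reducibility implies distortion without that hypothesis. So Theorem B gives the following statement, which in [EM] is conditional on the announcement.

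**Corollary.** *An element of $\mathrm{Diff}^\infty_+(S^1)$ is distorted if and only if $V_\infty=0$. In particular, every element with irrational rotation number is distorted.*

**Method.** Our use of generating vector fields resembles that of Dinamarca and Navas [DN]. They obtain exact estimates near a parabolic point by passing to a generating vector field $X\sim f-\mathrm{id}$, for which $Df^n=X\circ f^n/X$. The answer then depends only on $\max X$ and on the quadratic tangency.

We work with the nearly parabolic return maps of a circle diffeomorphism. Section 4 constructs the time coordinate of a generating field, with estimates that do not depend on the time spent in the bottlenecks. As a result, a map that is $\delta$-close to the identity in $C^s$ has a renormalization that is $O(\delta^{s-1})$-close to a rotation. Section 5 reverses this step with the same exponent. Comparing two different exponents gives Theorem B. When the exponents coincide and $s-1>1$, a doubly exponential decay rate survives as a conjugacy invariant, and this gives Theorem C. Theorem A is the borderline case $s-1=1$, where an almost invariant field $1/Dh$ can be written down explicitly.

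## 2. Preliminaries

### Norms

For a function $u$ on an interval, $[u]_\sigma$ denotes $\sup|D^\sigma u|$ if $\sigma$ is an integer. Otherwise it denotes the $(\sigma-\lfloor\sigma\rfloor)$-Hölder constant of $D^{\lfloor\sigma\rfloor}u$. Put
$$\|u\|_\sigma=\max\{[u]_k:\ k=0,1,\dots,\lfloor\sigma\rfloor,\sigma\}.$$
A second subscript indicates the interval. Unless stated otherwise, the constants $C$ (large) and $c$ (small) depend only on the exponents of regularity.

The usual product and composition estimates hold for these norms, with constants independent of the interval. We use the following standard facts, for $\sigma>1$.

**(S1)** Let $\phi_1,\dots,\phi_k$ be composable diffeomorphisms between intervals, with $D\phi_i\ge 1/K$ and $\tau=\sum_i\|D\phi_i-1\|_{\sigma-1}\le K$. Then their composition $\Phi$ satisfies $\|D\Phi^{\pm1}-1\|_{\sigma-1}\le C_K\tau$.

This follows by induction on the order from $\log D\Phi=\sum_i(\log D\phi_i)\circ\phi_{i-1}\cdots\phi_1$. Likewise, if $\tau=\sup_y\|V(\cdot,y)\|_\sigma\le1$, the time-one map of $dx/dy=b+V(x,y)$ is within $C\tau$ of $R_b$ in $C^\sigma$.

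**(S2)** If $\|DA\|_{\sigma-1}\le K$ and $\|D\psi_i-1\|_{\sigma-1}\le\tau\le1$, then $[\psi_1A\psi_2]_\sigma\le C_K([A]_\sigma+\tau)$.

**(S3)** If $u$ vanishes at the integers of $[0,\lfloor\sigma\rfloor]$, then $\|u\|_\sigma\le C[u]_\sigma$ on that interval, by Rolle's theorem. If $g\in\mathcal D^\sigma$ has rotation number $\alpha$, then $g-R_\alpha$ is periodic and has a zero, so $\|g-R_\alpha\|_\sigma\le C[g]_{\sigma,[0,1]}$.

**(S4)** On a compact interval, a sequence that converges uniformly and is bounded in $C^{\sigma'}$, with $\sigma'>\sigma$, converges in $C^\sigma$.

Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$. Fix a smooth $1$-periodic $\omega:\mathbb R\to[0,1]$ equal to $0$ near $0$ and to $1$ on $[1/4,3/4]$. We write $\exp X$ for the time-one map of a vector field $X$.

**Gluing.** Let $H>\mathrm{id}$ be a $C^\sigma$ diffeomorphism of $\mathbb R$ with $H(0)=1$, which is $C^1$-close to $T$ on $[-1,0]$. Put
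$$\psi(t)=t+\chi(t)\,(H(t-1)-t),\qquad \psi(t+j)=H^j(\psi(t))\qquad(t\in[0,1],\ j\in\mathbb Z).\tag{1}$$
Then $\psi$ is a $C^\sigma$ diffeomorphism of $\mathbb R$, and $\psi T=H\psi$.

### Renormalization

We may assume that the irrational rotation number is $\alpha=[0;a_1,a_2,\dots]\in(0,1)$. Let $p_n/q_n$ be its convergents, with $(p_{-1},q_{-1})=(1,0)$ and $(p_0,q_0)=(0,1)$. Put
$$\beta_n=(-1)^n(q_n\alpha-p_n),\qquad \alpha_n=\beta_n/\beta_{n-1}=[0;a_{n+1},a_{n+2},\dots].$$
Then $\beta_n=\alpha_0\cdots\alpha_n\to0$, and
$$p_{n+1}q_n-p_nq_{n+1}=(-1)^n,\qquad q_n\beta_{n-1}+q_{n-1}\beta_n=1,\qquad p_n\beta_{n-1}+p_{n-1}\beta_n=\alpha.\tag{2}$$

For $f\in\mathcal D^s$ with rotation number $\alpha$, define
$$F_n=F_n[f]=(f^{q_n}T^{-p_n})^{(-1)^n},\qquad M_n(f)=\max(F_n-\mathrm{id}).$$
Thus $F_{-1}=T$, $F_0=f$, $F_{n+1}=F_{n-1}F_n^{-a_{n+1}}$, and $\mathrm{id}<F_n<F_{n-1}$.

An **$n$-th renormalization** of $f$ is a map $\Gamma^{-1}F_n\Gamma$, where $\Gamma$ is an increasing, locally $C^s$ diffeomorphism of $\mathbb R$ with $\Gamma^{-1}F_{n-1}\Gamma=T$. In other words, $\Gamma$ is the time parametrization of a vector field generating $F_{n-1}$.

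Two choices of $\Gamma$ differ by an element of $\mathcal D^s$. So the $n$-th renormalizations form one conjugacy class $\mathcal R_n(f)$ of $\mathcal D^s$. Their rotation number is the ratio $\beta_n/\beta_{n-1}=\alpha_n$ of those of $F_n$ and $F_{n-1}$. We will use two further remarks.

* If $f_n\in\mathcal R_n(f)$, then $\mathcal R_k(f_n)=\mathcal R_{n+k}(f)$.
* If $f$ and $g$ have the same rotation number and a common $n$-th renormalization, they are conjugate in $\mathcal D^s$. Indeed, $T$ and $f$ are words in $F_{n-1},F_n$ that depend only on $\alpha$.

### Classical results used

Let $f\in\mathcal D^2$ have irrational rotation number.

**(D1)** For every $x$, the intervals $f^i([x,F_{n-1}(x)))$, $0\le i<q_n$, are pairwise disjoint modulo $1$. The same holds with $f^{-i}$ in place of $f^i$.

**(D2)** There is $K$ with $K^{-1}\le Df^{q_n}\le K$ for all $n$ (Denjoy). Moreover $Df^{q_n}\to1$ uniformly (Herman [H]; see also [N3, Corollary 2]).

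**(D3)** Every finite positive measure $\mu$ on the circle with $\int(\phi\circ f)Df\,d\mu=\int\phi\,d\mu$ for all continuous $\phi$ is a multiple of Lebesgue measure (Douady–Yoccoz [DY]).

## 3. Proof of Theorem A

In this section constants may depend on $f$. Write $\mathcal Ng=D^2g/Dg$, $q=q_n$, and $S=\sum_{i=0}^{q-1}Df^i$. By (D2),
$$K^{-2}S\le\sum_{i=j}^{j+q-1}Df^i\le K^2S\qquad(0\le j\le 2q).\tag{3}$$
The use of (D3) in the next lemma is inspired by [NT].

**Lemma 1.** *There are $\varepsilon_n\to0$ such that $|\mathcal Nf^j|\le\varepsilon_nS$ everywhere, for $0\le j\le2q_n$.*

*Proof.* We have $S\ge\sum_{k=1}^{n-1}Df^{q_k}\ge(n-1)/K$. The middle term of (3) equals $Df^j\cdot S\circ f^j$. Hence
$$Df^j/S\le K^3/(n-1)\qquad(0\le j\le2q).\tag{4}$$

Take arbitrary points $x_n$ and integers $0\le j_n\le2q_n$, and consider the measures on the circle
$$\mu_n=\frac1{S(x_n)}\sum_{i=0}^{j_n-1}Df^i(x_n)\,\delta_{f^i(x_n)}.$$
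Their masses are bounded, by (3). For continuous $\phi$, telescoping and (4) give
$$\int\big((\phi\circ f)Df-\phi\big)\,d\mu_n=\frac{\phi(f^{j_n}x_n)Df^{j_n}(x_n)-\phi(x_n)}{S(x_n)}\longrightarrow0.$$
By (D3), every weak limit of $(\mu_n)$ is a multiple of Lebesgue measure. The function $\mathcal Nf=D\log Df$ is continuous and has Lebesgue integral zero. By the chain rule,
$$\mathcal Nf^{j_n}(x_n)/S(x_n)=\int \mathcal Nf\,d\mu_n\longrightarrow0.\qquad\square$$

We now apply Herman's averaging twice:
$$h=\frac1{q^2}\sum_{0\le i,j<q}f^{i+j}\in\mathcal D^2,\qquad u=h\circ f-h=\frac1{q^2}\sum_{j=0}^{q-1}(f^{q+j}-f^j).$$
Lemma 1 gives $|D^2f^j|\le\varepsilon_nS\,Df^j$ for $j\le 2q$. With (3), we obtain the pointwise bounds
$$Dh\ge \frac{cS}{q},\qquad |D^2h|\le \frac{C\varepsilon_nS^2}{q},\qquad |Du|\le \frac{CS}{q^2},\qquad |D^2u|\le \frac{C\varepsilon_nS^2}{q^2}.$$
The conjugate $g=hfh^{-1}=\mathrm{id}+u\circ h^{-1}$ therefore satisfies $|Dg-1|\le C/q$ and
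$$|D^2g|\circ h=\left|\frac{D^2u}{(Dh)^2}-\frac{Du\,D^2h}{(Dh)^3}\right|\le C\varepsilon_n.$$
By (S3), $g\to R_\alpha$ in $C^2$ as $n\to\infty$. $\square$

## 4. Time coordinates and renormalization

Fix a real $s>2$ and put $m=\lfloor s\rfloor$.

Let $F=\mathrm{id}+v$ be a $C^s$ diffeomorphism of $\mathbb R$ with $v>0$. Put
$$x_j=F^j(0),\qquad \ell_j=x_{j+1}-x_j,\qquad J_j=[x_j,x_{j+2m+2}].$$
We build an approximate flow line by interpolating this orbit. Let $P_j$ be the polynomial of degree at most $m+1$ with $P_j(i)=x_i$ for $j\le i\le j+m+1$. Define
$$\gamma(t)=P_j(t)+\chi(t-j)\,\big(P_{j+1}(t)-P_j(t)\big)\qquad(t\in[j,j+1]).$$
Then $\gamma$ is $C^\infty$ and $\gamma(j)=x_j$.

Say that a function $w$ is **$(\theta,\eta)$-slow at $j$** if
$$\ell_j^{\,k-1}[w]_{k,J_j}\le\theta\eta^k\qquad\text{for }k\in\{1,\dots,m,s\}.$$

**Lemma 2.** *Let $\theta,\eta\in(0,4]$ with $\theta\eta\le c$, and let $v$ be $(\theta,\eta)$-slow at $j$.*

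1. *On $[j,j+m+1]$ we have $|D\gamma/\ell_j-1|\le\frac12$, and $|D^k\gamma|\le C\ell_j\theta\eta^{k-1}$ for $2\le k\le m+1$.*
2. *Let $G=\mathrm{id}+w$, where $0\le w\le v$ and $w$ is $(\theta,\eta)$-slow at $j$. Then $[\gamma^{-1}G\gamma-\mathrm{id}]_k\le C\theta\eta^k$ on $[j,j+m]$, for $k\in\{1,\dots,m,s\}$.*
3. *$\|\gamma^{-1}F\gamma-T\|_{s,[j,j+m]}\le C\theta\eta^s$.*

*Proof.* After an affine change of coordinate we may assume $j=0$ and $\ell_0=1$. Since $|Dv|\le c$ on $J_0$, we have $\frac12\le v\le2$ there.

For a map $\phi$, write $\bar\phi(z)=\eta\,\phi(z/\eta)$. Then $\bar F=\mathrm{id}+\eta W$, where $W(z)=v(z/\eta)$ satisfies $|W|\le2$ and $\|DW\|_{s-1}\le\theta$ on $\eta J_0$. Consider the operator
$$\Lambda\phi=\frac{\phi\circ\bar F-\phi}{\eta}=W\int_0^1D\phi\circ(\mathrm{id}+\tau\eta W)\,d\tau .$$
It shortens the domain by one fundamental interval, and $\|\Lambda\phi\|_{\sigma-1}\le C\|D\phi\|_{\sigma-1}$ for $1\le\sigma\le s$. Hence $\|\Lambda^kW\|_{s-k}\le C\theta$ on $\eta[x_0,x_{m+2}]$ for $1\le k\le m$.

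The forward differences of the orbit are $\Delta^{k+1}x_i=\eta^k(\Lambda^kW)(\eta x_i)$. So, for $0\le i\le m$,
$$|\Delta^{k+1}x_i|\le C\theta\eta^k\quad(1\le k\le m),\qquad|\Delta^{m+2}x_i|\le C\theta\eta^s.$$
The last bound uses $\|\Lambda^mW\|_{s-m}\le C\theta$ at two points at distance at most $2\eta$. Now
$$P_0(t)=\sum_{k=0}^{m+1}\Delta^kx_0\binom tk,\qquad P_{i+1}(t)-P_i(t)=\Delta^{m+2}x_i\binom{t-i-1}{m+1}.$$
Thus $\|\gamma-P_0\|_{m+2}\le C\theta\eta^s$ on $[0,m+1]$. On that interval we get
$$|D\gamma-1|\le C\theta\eta,\qquad |D^k\gamma|\le C\theta\eta^{k-1}\quad(2\le k\le m+1),\qquad|D^{m+2}\gamma|\le C\theta\eta^s.$$
This proves part 1. It also gives $\|D\bar\gamma-1\|_s\le C\theta$, and then $\|D\bar\gamma^{-1}-1\|_s\le C\theta$ by (S1).

For part 2, put $W_G(z)=w(z/\eta)$. Then $\bar\gamma^{-1}\bar G\bar\gamma=\mathrm{id}+\eta\Omega$, where
$$\Omega=\Big(W_G\int_0^1D\bar\gamma^{-1}\circ(\mathrm{id}+\tau\eta W_G)\,d\tau\Big)\circ\bar\gamma.$$
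Both factors are bounded, and their derivatives are $O(\theta)$ in $C^{s-1}$. So $\|D\Omega\|_{s-1}\le C\theta$. Since $\gamma^{-1}G\gamma(t)=t+\Omega(\eta t)$, part 2 follows.

Part 3 follows from part 2 with $G=F$ and from (S3), because $\gamma^{-1}F\gamma-T$ vanishes at the integers. $\square$

Suppose that Lemma 2 applies at every $j$, with parameters $(\theta,\eta_j)$. Then $\gamma$ is a diffeomorphism of $\mathbb R$. Apply (1) to $H=\gamma^{-1}F\gamma$. The resulting $\psi$ fixes the integers, and $\Gamma=\gamma\psi$ satisfies $\Gamma^{-1}F\Gamma=T$. By Lemma 2 and (S1), for every integer $a\ge0$,
$$\|D\psi^{\pm1}-1\|_{s-1,[0,a+2]}\le C\theta\sum_{j=-1}^{a}\eta_j^s,\tag{5}$$
provided the right side is small.

**Proposition 3.** *Let $f\in\mathcal D^s$ have irrational rotation number $\alpha\in(0,1)$, and suppose $\|f-R_\alpha\|_s\le\varepsilon$ with $0<\varepsilon\le c$.*

*(a) There is $f_1\in\mathcal R_1(f)$ with*
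$$\|f_1-R_{\alpha_1}\|_s\le C\varepsilon(\alpha+\varepsilon)^{s-2}.$$
*If also $\alpha\le c$, then $M_{n+1}(f)\le M_n(f_1)$ for all $n\ge0$.*

*(b) If $n\ge1$ and $\varepsilon\le c\beta_{n-1}^2$, there is $f_n\in\mathcal R_n(f)$ with $\|f_n-R_{\alpha_n}\|_s\le C\varepsilon\beta_{n-1}^{\,s-2}$.*

*Proof.* (a) Take $F=f$, and put $\delta=\alpha+\varepsilon\ge\max v$. We claim that
$$(Dv)^2\le6\varepsilon^2v/\delta.\tag{6}$$
If $\varepsilon\le\alpha/2$, this holds because $v\ge\delta/3$. Otherwise $\delta\le3\varepsilon$, and we use Glaeser's inequality $(Dv)^2\le2\varepsilon v$. That inequality follows from $0\le v(x+t)\le v(x)+tDv(x)+\varepsilon t^2/2$ for all $t$.

Put
$$\theta=4\varepsilon/\delta,\qquad\eta_j=\delta(\ell_j/\delta)^{1/s}\le\delta,$$
so that $\theta\eta_j\le4\varepsilon$. We check that $v$ is $(\theta,\eta_j)$-slow at $j$. Since $|Dv|\le\varepsilon$, we have $\ell_j/2\le v\le2\ell_j$ on $J_j$. For $k=1$, (6) gives $|Dv|\le4\varepsilon(\ell_j/\delta)^{1/2}\le\theta\eta_j$. For $2\le k\le s$,
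$$\ell_j^{k-1}\varepsilon=(\varepsilon/\delta)\,\delta^k(\ell_j/\delta)^{k-1}\le\theta\eta_j^k.$$

Let $a=a_1$, so that $x_a<1<x_{a+1}$. The essential point is that the errors are summable independently of $a$:
$$\theta\sum_{j=-1}^a\eta_j^s=\theta\delta^{s-1}\sum_{j=-1}^a\ell_j\le12\,\varepsilon\delta^{s-2}.\tag{7}$$

Now set
$$f_1=\Gamma^{-1}Tf^{-a}\Gamma=T^{-a}\psi^{-1}A\psi,\qquad A=\gamma^{-1}T\gamma.$$
The map $A$ sends $[0,1]$ into $[a,a+2]$. Also $\ell_0=v(1)\in[\ell_a/2,2\ell_a]$. Part 1 of Lemma 2, at $j=0$ and $j=a$, and the chain rule give on $[0,1]$
$$|DA|\le C,\qquad|D^kA|\le C\theta\delta^{k-1}\quad(2\le k\le m+1).$$
Taking $k=\lceil s\rceil$, we get $[A]_{s,[0,1]}\le C\theta\delta^{s-1}\le C\varepsilon\delta^{s-2}$. The estimate on $f_1$ follows from (5), (7), (S2) and (S3).

If $\alpha\le c$, then $D\Gamma\le C\delta\le1$ on $[0,a+2]$. Moreover $\Gamma([0,a+1])\supset[0,1]$, $F_{n+1}[f]=\Gamma F_n[f_1]\Gamma^{-1}$, and $\mathrm{id}<F_n[f_1]<T$. Hence $M_{n+1}(f)\le M_n(f_1)$.

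(b) Take $F=F_{n-1}$, $G=F_n$ and $\beta=\beta_{n-1}$. Since $q_{n-1}\le q_n\le1/\beta$, (S1) gives
$$\|F-R_\beta\|_s+\|G-R_{\beta_n}\|_s\le C\varepsilon/\beta.$$
In particular $\beta/2\le\ell_j\le2\beta$. So $F-\mathrm{id}$ and $G-\mathrm{id}$ are $(\theta,\beta)$-slow at every $j$, with $\theta=C\varepsilon/\beta^2$.

The map $A=\gamma^{-1}G\gamma$ sends $[0,1]$ into $[0,2]$. Put $f_n=\psi^{-1}A\psi$. Part 2 of Lemma 2, (5) with $a=0$, (S2) and (S3) give $\|f_n-R_{\alpha_n}\|_s\le C\theta\beta^s\le C\varepsilon\beta^{s-2}$. $\square$

The next lemma is a form of the classical convergence of renormalizations. It lets us enter the regime of Proposition 3.

**Lemma 4.** *Let $f\in\mathcal D^{s'}$, with $s<s'<\infty$, have irrational rotation number. Then there are $f_n\in\mathcal R_n(f)$ with $\|f_n-R_{\alpha_n}\|_s\to0$.*

*Proof.* Take $F=F_{n-1}$, $G=F_n$ and $J=[x_{-2},x_3]$. Up to integer translations, $F$ and $G$ are iterates $f^{\pm j}$ with $j\le q_n$. By (D1), $\sum_{0\le i<q_n}|f^{\pm i}(J)|\le5$.

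Identify each interval $f^{\pm i}(J)$ affinely with $[0,1]$. The restrictions of $f^{\pm1}$ become maps $\phi_i$ with $D\phi_i\ge1/C_f$ and $\|D\phi_i-1\|_{s'-1}\le C_f|f^{\pm i}(J)|$. By (S1), their compositions are bounded in $C^{s'}$.

By (D2), $DF\to1$ and $DG\to1$ uniformly. It follows that $H(t)=F(\ell_0t)/\ell_0$ and $A(t)=G(\ell_0t)/\ell_0$ are bounded in $C^{s'}[-1,2]$ for large $n$. By (S4), $DH$ and $DA$ tend to $1$ in $C^{s-1}[-1,2]$.

Since $H(0)=1$, formula (1) gives maps $\psi$ tending to the identity in $C^s[0,2]$, and $\psi([0,2])\supset A([0,1])$. Then $f_n=\psi^{-1}A\psi$ has the required property, by (S2) and (S3). $\square$

## 5. Inverse renormalization

**Proposition 5.** *Let $2<r\le s<\infty$, let $\alpha\in(0,1)$ be irrational, and let $n\ge1$. Suppose that $g_*\in\mathcal D^s$ has rotation number $\alpha_n$ and that $\|g_*-R_{\alpha_n}\|_r\le\varepsilon$, with $\varepsilon>0$. In each case below there is $g\in\mathcal D^s$ with rotation number $\alpha$, with $g_*\in\mathcal R_n(g)$, and satisfying the stated bound.*

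*(a) If $\varepsilon\le c\beta_{n-1}^{\,r-2}$, the bound is $\|g-R_\alpha\|_r\le C\varepsilon\beta_{n-1}^{\,2-r}$.*

*(b) If $n=1$ and $\varepsilon\le c$, the bound is $\|g-R_\alpha\|_r\le C\varepsilon^{1/(r-1)}$.*

*Proof.* Put $u=g_*-R_{\alpha_n}$.

(a) We use the standard description of renormalization as a linear change of coordinates for a flow on the torus. For $y\in[0,1]$, put
$$k_y(x)=x+y\alpha_n+\chi(y)u(x),\qquad V(x,y)=\chi'(y)\,u(k_y^{-1}(x)).$$
The function $V$ extends to a $\mathbb Z^2$-periodic $C^s$ function on $\mathbb R^2$, with $C^r$ norm at most $C\varepsilon$. The foliation $dx/dy=\alpha_n+V$ has holonomy $g_*$ from $y=0$ to $y=1$.

Make the unimodular change of coordinates
$$x=q_nX-p_nY,\qquad y=p_{n-1}Y-q_{n-1}X.$$
Its inverse is $(X,Y)=(-1)^n(p_{n-1}x+p_ny,\ q_{n-1}x+q_ny)$. Write $\beta=\beta_{n-1}$. By (2), the foliation becomes
$$\frac{dX}{dY}=\frac{p_{n-1}(\alpha_n+V)+p_n}{q_{n-1}(\alpha_n+V)+q_n}=\alpha+\frac{(-1)^n\beta^2V}{1+\beta q_{n-1}V}.$$
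Since $q_{n-1}\le q_n\le1/\beta$, the last term has $C^r$ norm at most $C\varepsilon\beta^{2-r}$ as a function of $X$. Let $g\in\mathcal D^s$ be the holonomy from $Y=0$ to $Y=1$. By (S1), it satisfies the required bound.

Each of the lines $y=0$ and $Y=0$ meets every leaf exactly once, transversally. Let $\Gamma$ be the holonomy from the first line to the second. A lattice translation acts on the space of leaves. If its $(x,y)$-coordinates are $(i,j)$, it acts on the first line as $T^ig_*^{-j}$. If its $(X,Y)$-coordinates are $(I,J)$, it acts on the second line as $T^Ig^{-J}$. Hence
$$\Gamma^{-1}T\Gamma=T^{q_n}g_*^{q_{n-1}},\qquad\Gamma^{-1}g\Gamma=T^{p_n}g_*^{p_{n-1}}.$$
The first identity shows that $\Gamma$ is increasing. The rotation number of $g$ is then $(p_n+p_{n-1}\alpha_n)/(q_n+q_{n-1}\alpha_n)=\alpha$. By (2), the two identities give $\Gamma^{-1}F_{n-1}[g]\Gamma=T$ and $\Gamma^{-1}F_n[g]\Gamma=g_*$.

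(b) Put $d=\varepsilon^{1/(r-1)}$. If $d\le\alpha$, then $\varepsilon\alpha^{2-r}\le d$ and (a) applies. So assume $d>\alpha$. Put
$$L=1/\alpha,\qquad N=1/(8d),\qquad A=T^{a_1}g_*=R_L+u.$$
Then $N$ is large and $L>8N$.

First we spread $u$ over about $N$ unit intervals. Define
$$\Phi(t)=t+(1-\chi(t/N))\,u(t)\qquad(t\in[-2,A(0)]).$$
On $[-2,0]$ we have $\Phi A=R_L\Phi$. This relation extends $\Phi$ to a $C^s$ diffeomorphism of $\mathbb R$. The map $B=\Phi T\Phi^{-1}$ commutes with $R_L$. For $t$ in the fundamental interval $[-1,A(0)-1]$ of $A$,
$$(B-T)(\Phi(t))=\big(\chi(t/N)-\chi((t+1)/N)\big)\,u(t).$$
Hence $\|B-T\|_r\le C\varepsilon d$, and $B=T$ outside $[-2,N]+L\mathbb Z$.

Next we choose a vector field with maximum $d$ and period $L$. Let $X=\mu+(d-\mu)\omega$, where $\mu\in(0,d)$ is such that $\int_0^1dx/X=L$. This is possible because the integral equals $1/d<L$ at $\mu=d$ and diverges as $\mu\to0$. We have $\|X\|_r\le Cd$, so $\|\exp X-R_\alpha\|_r\le Cd$.

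The flow line $\phi(t)=\exp(tX)(\frac12)$ satisfies $\phi R_L=T\phi$, and $\phi(t)=\frac12+d\cdot t$ for $|t|\le2N$. Let $g=\phi B\phi^{-1}\in\mathcal D^s$. It equals $\exp X$ outside $\phi([-2,N])+\mathbb Z$. For $t\in[-2,N]$ we have $(g-\exp X)(\phi(t))=d\cdot(B-T)(t)$. Therefore
$$\|g-\exp X\|_r\le C\varepsilon d^{\,2-r}=Cd.$$

Finally, $\Gamma=\phi\Phi$ conjugates $T$ to $g$ and $A$ to $T$. So $g$ has rotation number $1/L=\alpha$, and $\Gamma^{-1}Tg^{-a_1}\Gamma=g_*$. $\square$

## 6. Proof of Theorem B

By increasing $r$ and decreasing $s$, we may assume that $2<r<s<s'<\infty$ and $f\in\mathcal D^{s'}$. Take renormalizations in class $C^s$, and put
$$e_n=\inf_{g\in\mathcal R_n(f)}\|g-R_{\alpha_n}\|_r,\qquad E_n=\inf_{g\in\mathcal R_n(f)}\|g-R_{\alpha_n}\|_s.$$
By Lemma 4, $e_n\le CE_n\to0$. We must show that $e_0=0$.

Suppose $e_0>0$. By Proposition 5(a), every $e_n$ is then positive. Put $u_n=-\log e_n$ and $U_n=-\log E_n$, so that
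$$U_n\to\infty,\qquad u_n\ge U_n-C.\tag{8}$$

Write $b_n=-\log\alpha_n$. For $k\ge0$, let $b=b_n+\dots+b_{n+k-1}$. For all large $n$, Propositions 3 and 5 give
$$U_{n+k}\ge U_n+(s-2)b-C\quad\text{if }b\le U_n/3,\tag{9}$$
$$U_{n+1}\ge U_n+(s-2)\min(b_n,U_n)-C,\tag{10}$$
$$u_{n+k}\le u_n+(r-2)b+C,\tag{11}$$
$$u_{n+1}\le u_n+(r-2)\min(b_n,u_n)+C.\tag{12}$$
Indeed, (9) and (10) are Proposition 3(b) and 3(a) with $\varepsilon=2E_n$. Inequality (11) is Proposition 5(a) with $\varepsilon=2e_{n+k}$; if the smallness hypothesis there fails, (11) holds anyway because $u_n\ge0$. Inequality (12) combines (11) for $k=1$ with Proposition 5(b).

Given a large $n$, choose the largest $k\ge0$ with $b\le U_n/3$. Put $n^*=n+k+1$ and $b'=b_{n+k}$, and define
$$U'=U_n+(s-2)b,\qquad U''=U'+(s-2)\min(b',U').$$
By (9) and (10), $U_{n^*}\ge U''-C$. Since $b+b'>U_n/3$ and $U'\ge U_n$, we also have $U''\ge\frac{s+1}{3}U_n$.

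Let $K=\max(1,u_n/U_n)$ and $\xi=\frac{r-2}{s-2}\in(0,1)$. By (11),
$$u_{n+k}\le K\big(U_n+(r-2)b\big)+C\le KU'+C.$$
Then (12) gives
$$u_{n^*}\le K\Big(U_n+(r-2)\big(b+\min(b',U')\big)\Big)+C=K\big((1-\xi)U_n+\xi U''\big)+C\le K\vartheta U''+C,$$
where $\vartheta=\xi+\frac{3(1-\xi)}{s+1}<1$.

Fix $\vartheta'\in(\vartheta,1)$. For all large $n$ we have shown that
$$u_{n^*}/U_{n^*}\le\vartheta'\max(1,\,u_n/U_n).$$
Iterating $n\mapsto n^*$, we find infinitely many $n$ with $u_n/U_n\le\vartheta'$. This contradicts (8). Hence $e_0=0$.

The conjugacies obtained lie in $\mathcal D^s$. The mollifications $h_j$ of such a map $h$ lie in $\mathcal D^\infty$. The maps $h_jfh_j^{-1}$ are bounded in $C^s$ and converge uniformly to $hfh^{-1}$, so they converge in $C^r$ by (S4). Thus the conjugacies can be taken $C^\infty$. If $f\in\mathcal D^\infty$, this holds for every $r$, and a diagonal sequence converges in $C^\infty$. $\square$

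## 7. Proof of Theorem C

Fix a real $r>2$, and put $\kappa=r-1>1$ and $m=\lfloor r\rfloor$. The obstruction is the rate of decay of $M_n$.

**Lemma 6.** *There is $b>0$, depending only on $r$, with the following property. Let $0<\lambda<1$, and suppose that $\alpha_n\le b\lambda^{\kappa^n}$ for all $n\ge0$. If $g\in\mathcal D^r$ has rotation number $\alpha$ and $\|g-R_\alpha\|_r\le b\lambda$, then $M_n(g)\le\lambda^{\kappa^n}$ for all $n\ge0$.*

*Proof.* Let $c,C$ be the constants of Proposition 3 for $s=r$. Choose $b\le\min(c,\frac12)$ with $C(2b)^{r-2}\le1$, and put $\varepsilon_n=b\lambda^{\kappa^n}$. Then $C\varepsilon_n(2\varepsilon_n)^{r-2}\le\varepsilon_{n+1}$.

So Proposition 3(a) produces successive renormalizations $g_0=g,g_1,g_2,\dots$ with $\|g_n-R_{\alpha_n}\|_r\le\varepsilon_n$. It also gives
$$M_n(g)\le M_{n-1}(g_1)\le\dots\le M_0(g_n)\le2\varepsilon_n.\qquad\square$$

**Lemma 7.** *There is $\lambda_*\in(0,1)$, depending only on $r$, with the following property. For every sequence $(A_n)$ there is $f\in\mathcal D^r$, a $C^r$ limit of smooth diffeomorphisms, whose rotation number is $[0;a_1,a_2,\dots]$ with $a_n\ge A_n$, and such that $M_n(f)\ge\lambda_*^{\kappa^n}$ for all $n\ge0$.*

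*Proof.* We use successive periodic approximations, in the spirit of Anosov and Katok [AK]. Here, however, the size of each perturbation is prescribed in advance. For a small $c_0\le1/12$ depending only on $r$, define
$$d_0=1,\qquad d_{n+1}=c_0\,8^{-n}d_n^{\,\kappa}.$$
Then $\kappa^{-n}\log(1/d_{n+1})=\sum_{k\le n}\kappa^{-k}\log(8^k/c_0)$, which is bounded because $\kappa>1$. So there is $\lambda_*\in(0,1)$ with
$$d_{n+1}/2\ge\lambda_*^{\kappa^n}\qquad(n\ge0).\tag{13}$$

*The data at stage $n$.* We have chosen $a_1,\dots,a_n$ and a smooth, positive, $1$-periodic vector field $X_n$ with $\int_0^1dx/X_n=q_n$. Put
$$f^{(n)}=\exp(p_nX_n),\qquad t_n(x)=\int_0^x\frac{dy}{X_n(y)}.$$
The intervals $t_n^{-1}([j,j+1])$ divide the circle into $q_n$ *cells*. The map $f^{(n)}$ permutes them cyclically, and their endpoints form the orbit of $0$.

We also have a set of $N_n\ge4^{-n}/d_n$ *good* cells, on each of which
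$$\|X_n/d_n-1\|_{m+1}<\tfrac12.\tag{14}$$
We start with $X_0=1$ and $N_0=1$.

*Step 1: a perturbation on the good cells.* Let $\sigma=(-1)^n$ and
$$Z=\frac{d_{n+1}}{d_n}\,(\omega\circ t_n)\,X_n.$$
This field is invariant under $f^{(n)}$ and vanishes near the endpoints of all cells. Let $Z^\flat$ equal $Z$ on the good cells and $0$ elsewhere. Put
$$\tilde f=\exp(\sigma Z^\flat/N_n)\circ f^{(n)}.$$
By (14), $|D^kZ^\flat|\le Cd_{n+1}d_n^{-k}$ for $k\le m+1$. Interpolating between $k=m$ and $k=m+1$, we get
$$\|Z^\flat/N_n\|_r\le Cd_{n+1}d_n^{-r}\cdot4^nd_n=Cc_02^{-n}.\tag{15}$$

The map $\tilde f$ preserves $Z$, and it has the same orbit of $0$ as $f^{(n)}$. In $q_n$ steps, each cell passes through every good cell exactly once. Therefore $\tilde f^{\,q_n}=T^{p_n}\exp(\sigma Z)$.

*Step 2: opening the bottlenecks.* The map $P=\exp(-\sigma Z/q_n)\circ\tilde f$ preserves $Z$ and satisfies $P^{q_n}=T^{p_n}$. So it also preserves the positive periodic field $W=\sum_{i=0}^{q_n-1}(P^i)_*\partial_x$.

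The integral $\int_0^1dx/(Z+\mu W)$ is continuous and decreasing in $\mu>0$, and it diverges as $\mu\to0$. So for each large integer $a_{n+1}$ there is $\mu$ for which it equals $q_{n+1}=a_{n+1}q_n+q_{n-1}$. Moreover $\mu\to0$ as $a_{n+1}\to\infty$. Put $X_{n+1}=Z+\mu W$.

Since $P$ preserves $X_{n+1}$, it belongs to the flow of $X_{n+1}$. Since $P^{q_n}=T^{p_n}$, its time is $p_nq_{n+1}/q_n$. By (2),
$$f^{(n+1)}=\exp(p_{n+1}X_{n+1})=\exp(\sigma X_{n+1}/q_n)\circ P.$$
Hence
$$f^{(n+1)}\to\tilde f\ \text{ in }C^\infty\quad\text{as }a_{n+1}\to\infty.\tag{16}$$

*Step 3: the new good cells.* Let $I$ be the middle half, in the coordinate $t_n$, of a good cell of stage $n$. On $I$ we have $X_{n+1}/d_{n+1}=X_n/d_n+\mu W/d_{n+1}$. Also $\int_Idx/X_{n+1}\to d_n/(2d_{n+1})$ as $\mu\to0$.

Declare good the new cells contained in such intervals $I$. For large $a_{n+1}$ they satisfy (14) at stage $n+1$. Since $d_n/d_{n+1}\ge12$, each $I$ contains at least
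$$\frac{d_n}{2d_{n+1}}-3\ge \frac{d_n}{4d_{n+1}}$$
of them. Thus $N_{n+1}\ge4^{-n-1}/d_{n+1}$.

*Step 4: keeping the displacements.* Regard $F_n[g]$ as a word in $g$ and $T$, determined by $a_1,\dots,a_n$. By (2), $F_n[f^{(n+1)}]=\exp X_{n+1}$. This map sends the left endpoint of a new good cell to its right endpoint. That cell has length greater than $d_{n+1}/2$, and its endpoints lie on the orbit of $0$. So there is an integer $i_n$ such that $g=f^{(n+1)}$ satisfies
$$F_n[g]\big(g^{i_n}(0)\big)-g^{i_n}(0)>d_{n+1}/2.\tag{17}$$

This is an open condition on finitely many points of the orbit of $0$. Step 1 does not change that orbit. So by (16), for large $a_{n+1}$, the map $f^{(n+1)}$ also inherits from $f^{(n)}$ the conditions (17) with indices $0,\dots,n-1$.

*Convergence.* As long as $\|f^{(n)}-\mathrm{id}\|_r\le\frac12$, (15) and (S1) give $\|\tilde f-f^{(n)}\|_r\le C_1c_02^{-n}$, where $C_1$ depends only on $r$. Choose $a_{n+1}\ge A_{n+1}$ large enough for Steps 2–4, and so that
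$$\|f^{(n+1)}-f^{(n)}\|_r\le2C_1c_02^{-n}.$$
If $4C_1c_0\le\frac12$, the bound $\|f^{(n)}-\mathrm{id}\|_r\le\frac12$ persists. Then $f^{(n)}$ converges in $C^r$ to some $f\in\mathcal D^r$, whose rotation number is $\lim p_n/q_n=[0;a_1,a_2,\dots]$. Passing to the limit in (17) and using (13), we obtain $M_n(f)\ge\lambda_*^{\kappa^n}$. $\square$

*End of the proof of Theorem C.* Let $\lambda=\lambda_*/2$. Apply Lemma 7 with $A_{n+1}=1/(b\lambda^{\kappa^n})$. Then $\alpha_n<1/a_{n+1}\le b\lambda^{\kappa^n}$ for all $n$.

Let $g=hfh^{-1}\in\mathcal D^r$, where $h$ is a bi-Lipschitz homeomorphism commuting with $T$. There is $c_h>0$ such that
$$M_n(g)\ge c_hM_n(f)\ge c_h\,2^{\kappa^n}\lambda^{\kappa^n}.$$
For large $n$ this exceeds $\lambda^{\kappa^n}$. By Lemma 6, $\|g-R_\alpha\|_r>b\lambda$. This proves the theorem with $\varepsilon_0=b\lambda$. $\square$
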